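\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\AAA}{\mathbb A}
\newcommand{\frkp}{\mathfrak p}
\newcommand{\frke}{\mathfrak e}
\newcommand{\cala}{\mathcal A}
\newcommand{\cale}{\mathcal E}
\newcommand{\calf}{\mathcal F}
\newcommand{\cali}{\mathcal I}
\newcommand{\calo}{\mathcal O}
\newcommand{\calr}{\mathcal R}
\newcommand{\cals}{\mathcal S}
\newcommand{\calv}{\mathcal V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bfe}{\mathbf e}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
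\title[Siegel series and central $L$-values]{Siegel series and the non-vanishing of central values of $L$-functions on $\GL_{2n+1}\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a tempered representation generated by a Siegel cusp form of any degree $n$, any level and any cohomological weight. We prove that the central value $L(1/2,\sigma\times(f\otimes\chi))$ is non-zero when $f$ is a newform of weight two and prime level which is Eisenstein modulo a large prime, under explicit conditions on the level and on the quadratic character $\chi$. In particular, every regular algebraic self-dual cuspidal representation of $\GL_{2n+1}$ over $\QQ$ has infinitely many twists by newforms of weight two with non-zero central value.
\end{abstract}
\maketitle

\section{Introduction}
The Siegel series is a polynomial in one variable, and two substitutions for this variable lead to two kinds of $L$-values. A power of a prime gives the Fourier coefficients of the Siegel Eisenstein series. The restriction of this series to the diagonal represents the standard $L$-function of a Siegel cusp form (cf. \cite{PSR}). The Satake parameter of an elliptic cusp form $f$ gives the Fourier coefficients of the Duke--Imamoglu--Ikeda lift of $f$ (cf. \cite{Ik1}, \cite{IY}). Ikeda \cite{Ik2} conjectured that the restriction of this lift represents a square root of the central value of the standard $L$-function twisted by $f$. Ichino \cite{Ich} proved this in degree one, and Atobe \cite{At} related the non-vanishing of such restrictions to the Gan--Gross--Prasad conjecture. Thanks to the explicit formulas of Katsurada \cite{Kat} and of Ikeda and Katsurada \cite{IK}, both restrictions can be computed in examples.

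However, these formulas do not tell us whether, for a given Siegel cusp form, the central value is non-zero for even one $f$. This is a case of a basic problem: given a cuspidal representation $\pi$ of $\GL_N$, find a cusp form $f$ on $\mathrm{PGL}_2$ such that $L(1/2,\pi\times f)\ne0$. Averaging over $f$ has given such results for $N=3$ (cf. \cite{Li}, \cite{Kh}), and Blomer, Li and Miller \cite{BLM} reached $N=4$ by spectral reciprocity. In higher degree, $p$-adic methods are known for twists by Dirichlet characters (cf. \cite{DJR}), but we know of no published result of the above kind for general $\pi$ with $N\ge5$. In this paper we solve the problem for all regular algebraic self-dual $\pi$ of odd degree over $\QQ$, and we specify forms $f$ which work.

Let us state the result precisely. Let $G_n\subset\GL_{2n}$ be the symplectic group of degree $n\ge1$ over $\QQ$. Let $\sigma$ be an irreducible cuspidal automorphic representation of $G_n(\AAA)$ satisfying
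\begin{itemize}
\item[(A)] $\sigma_\infty$ is a holomorphic discrete series representation, and $\sigma_\ell$ is tempered for every prime $\ell$.
\end{itemize}
Thus $\sigma$ is generated by a Siegel cusp form of weight $k_1\ge\cdots\ge k_n\ge n+1$ and arbitrary level. If $\sigma_q$ has a $G_n(\ZZ_q)$-fixed vector and Satake parameters $\beta_1,\ldots,\beta_n$, we call it unramified and put
\[\Delta_q(X)=(1-X)\prod_{i=1}^n(1-\beta_iX)(1-\beta_i^{-1}X).\]
The coefficients of $\Delta_q$ are algebraic, and integral outside $q$. Let $\frkp$ be a prime of $\overline\QQ$ above $p\ge5$. A newform $f=\sum a_m\bfe(mz)\in S_2(\Gamma_0(q))$ of prime level $q$ is said to be {\it Eisenstein modulo $\frkp$} if $a_q=1$ and $a_\ell\equiv1+\ell\bmod\frkp$ for all primes $\ell\ne q$. By Mazur \cite{Ma1}, such an $f$ exists if and only if $q\equiv1\bmod p$.

\begin{theorem}\label{th.1.1}
Let $\sigma$ satisfy {\rm (A)}, and let $\chi$ be a quadratic Dirichlet character with $\chi(-1)=(-1)^{n+1}$. Then there is a finite set $\Sigma$ of primes, depending only on $\sigma$ and $\chi$, with the following property. Let $\frkp$ be a prime of $\overline\QQ$ above $p\notin\Sigma$, and let $q$ be a prime such that $\sigma_q$ is unramified and
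\[\chi(q)=-1,\qquad \Delta_q(-1)\not\equiv0\bmod\frkp.\]
Then every newform $f\in S_2(\Gamma_0(q))$ which is Eisenstein modulo $\frkp$ satisfies
\[L(1/2,\sigma\times(f\otimes\chi))\ne0.\]
\end{theorem}

The $L$-function here has degree $4n+2$. Its root number is $-\chi(q)$, so the first condition on $q$ is necessary. For a Siegel eigenform of level one, the second condition says that $\frkp$ does not divide the eigenvalue of $T(q)$ (cf. Section 8).

The archimedean parameter of a regular algebraic self-dual cuspidal representation of $\GL_{2n+1}(\AAA)$ has exactly one summand of dimension one. We write it as $\mathrm{sgn}^\epsilon$, and call $\epsilon\in\ZZ/2\ZZ$ the parity of the representation.

\begin{corollary}\label{cor.1.1}
Let $\pi_1,\ldots,\pi_r$ be regular algebraic self-dual cuspidal representations of general linear groups over $\QQ$, of odd degrees at least three and of the same parity. Then there are a quadratic character $\xi$ and a set of primes $q$ of positive density, for each of which some newform $f\in S_2(\Gamma_0(q))$ satisfies
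\[\prod_{i=1}^rL(1/2,\pi_i\times(f\otimes\xi))\ne0.\]
\end{corollary}

We obtain Theorem \ref{th.1.1} from the non-vanishing of the restrictions considered by Ikeda.

\begin{theorem}\label{th.1.2}
Under the assumptions of Theorem \ref{th.1.1}, let $\Pi$ be the Ikeda--Yamana lift of $f\otimes\chi$ to $G_{2n}(\AAA)$. Then there are $\Psi\in\Pi$ and $\varphi\in\sigma$ such that
\begin{equation}\label{eq.period}
\int_{[G_n]}\int_{[G_n]}\Psi(\iota(g_1,g_2))\,\overline{\varphi(g_1)}\,\varphi(g_2^\natural)\,dg_1\,dg_2\ne0.
\end{equation}
\end{theorem}

The proofs are given in Sections 6 and 7. Our model is the case $n=0$, due to Mazur \cite{Ma2} (see also Gross \cite{Gr}), in which the central value is compared modulo $\frkp$ with a class number. In degree $n$ the class number is replaced by $L(1,\sigma\otimes\chi)$, which is non-zero because it lies on the edge of the critical strip. For an Eisenstein newform, the two substitutions in the Siegel series are congruent. Hence the lift of $f\otimes\chi$ is congruent to a Siegel Eisenstein series of weight $n+1$ (Theorem \ref{th.4.1}). That congruences pass to lifts is a familiar principle (cf. \cite{Mi}). The integrality needed at $p$ will be read off from the formula of \cite{IK}.

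Two obstacles remain. Firstly, the level $q$ grows with $p$, so that the denominators in the pullback formula could involve $p$. We overcome this by constructing a vector at $q$ whose restriction to $G_n\times G_n$ is unramified (Proposition \ref{prop.2.3}). The period \eqref{eq.period} is then computed by one linear form, independent of $p$, $q$ and $f$. Secondly, we have to show that a non-zero period forces a non-zero central value (Theorem \ref{th.7.1}). For this we restrict a residual representation of degree $2n+2$, and obtain a pole of an Eisenstein series of degree $n+2$. This step is modelled on the tower property of Rallis \cite{Ra} and on the use of residual representations by Ginzburg, Jiang and Rallis \cite{GJR}.

To pass between $G_n$ and $\GL_{2n+1}$ we use Arthur's classification \cite{Ar}, completed by \cite{AGIKMS} and \cite{HD}. We do not make the set $\Sigma$ explicit, and the method says nothing about non-algebraic $\pi$.

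\medskip
{\bf Notation.} We regard $\overline\QQ$ as a subfield of $\CC$, and denote by $\calo_\frkp$ its valuation ring at $\frkp$. Put $\bfe(x)=e^{2\pi ix}$, and let $\psi$ be the character of $\AAA/\QQ$ with $\psi_\infty=\bfe$. Put $[G]=G(\QQ)\backslash G(\AAA)$. For $t\in\QQ^\times$, let $\chi_t$ be the character attached to $\QQ(\sqrt t)$. For a non-degenerate symmetric matrix $T$ of degree $2n$, put $\chi_T=\chi_{(-1)^n\det T}$. A product of Dirichlet characters always means the associated primitive character. For a negative fundamental discriminant $d$, put $H(d)=2h_d/w_d$, where $h_d$ is the class number and $w_d$ the number of units. Thus $H(d)=\pi^{-1}|d|^{1/2}L(1,\chi_d)$.

The Siegel parabolic subgroup $P_m$ of $G_m$ consists of the elements $\mathbf m(A)\mathbf n(B)$ with $A\in\GL_m$ and $B\in\Sym_m$, and $w$ is the usual Weyl element. Let $\iota:G_a\times G_b\to G_{a+b}$ be the embedding which induces $(Z_1,Z_2)\mapsto Z_1\bot Z_2$ on the Siegel upper half spaces. We fix $\delta\in G_{2n}(\ZZ)$ as in the doubling method. Thus $g\mapsto P_{2n}\delta\iota(g,1)$ is an open embedding of $G_n$ in $P_{2n}\backslash G_{2n}$, and the stabilizer of $P_{2n}\delta$ in $G_n\times G_n$ is $\{(g,g^\natural)\}$, where $\natural$ is conjugation by an integral similitude of factor $-1$. A superscript $S$ on an $L$-function means that the Euler factors in $S$ are removed.

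\section{Siegel series and degenerate principal series}
Let $\ell$ be a prime. For a character $\mu$ of $\QQ_\ell^\times$, let $I_m(\mu)$ be the space of smooth functions on $G_m(\QQ_\ell)$ such that
\[h(\mathbf m(A)\mathbf n(B)g)=\mu(\det A)|\det A|^{(m+1)/2}h(g).\]
Let $\chi$ be a Dirichlet character with $\chi^2=1$. For $z\in\CC^\times$ put
\[I(\chi_\ell,z)=I_{2n}\bigl(\chi_\ell\, z^{\ord}\,|\cdot|^{1/2}\bigr).\]
For $h\in I(\chi_\ell,1)$, let $h_z\in I(\chi_\ell,z)$ be the function with the same restriction to $G_{2n}(\ZZ_\ell)$. We call $h$ {\it integral} if its values lie in $\ZZ[1/\ell]$. For a non-degenerate $T\in\Sym_{2n}(\QQ)$ put
\[W_T(h_z)=\bigl(1-\chi\chi_T(\ell)z\ell^{-1}\bigr)\int_{\Sym_{2n}(\QQ_\ell)}h_z(w\mathbf n(B))\psi_\ell(-\tr(TB))\,dB,\]
where $\Sym_{2n}(\ZZ_\ell)$ has volume one. The integral is defined by analytic continuation. By \cite{Kar}, it equals the integral over a large lattice independent of $z$, and hence it is a finite sum. This gives the following.

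\begin{lemma}\label{lem.2.1}
If $h$ is integral, then $W_T(h_z)$ is a Laurent polynomial in $z$ whose coefficients are algebraic, and integral outside $\ell$.
\end{lemma}

Assume that $\chi_\ell$ is unramified, and let $h^0$ be equal to $1$ on $G_{2n}(\ZZ_\ell)$. For $h=h^0$ the above integral is the Siegel series. With $X=\chi(\ell)z\ell^{-n-1}$, we have
\begin{equation}\label{eq.siegel}
W_T(h^0_z)=(1-X)\prod_{i=1}^n(1-\ell^{2i}X^2)\cdot F_\ell(T,X),
\end{equation}
where $F_\ell(T,X)\in\ZZ[X]$ is the polynomial of [\cite{IK}, Section 2] if $T$ is half-integral over $\ZZ_\ell$, and is zero otherwise. In the former case, write $(-4)^n\det T=d_Tu^2$ with $d_T$ the discriminant of $\chi_T$, and put $\frke_T=2\,\ord_\ell(u)$. The next statement is close to the integrality in Kohnen's formula \cite{Ko2}.

\begin{proposition}\label{prop.2.1}
We have $\ell^{\frke_T/2}F_\ell(T,\ell^{-n-1}Z)\in\ZZ[Z,Z^{-1}]$.
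\end{proposition}
\begin{proof}
Put $Y=\ell^{1/2}$. By [\cite{IK}, Theorem 1.1 and Section 4], there are non-negative integers $e_1,\ldots,e_{2n}=\frke_T$, with $e_i$ even for even $i$, and Laurent polynomials $\calf_1,\ldots,\calf_{2n}$ in $X^{1/2}$ such that
\begin{gather*}
\calf_1(X)=X^{-e_1/2}(1+X+\cdots+X^{e_1}),\qquad\calf_i(X^{-1})=\pm\calf_i(X),\\
\calf_i(X)=C_i(X)\calf_{i-1}(YX)\pm C_i(X^{-1})\calf_{i-1}(YX^{-1}),\\
\calf_{2n}(X)=\calf_{2n}(X^{-1})=X^{-\frke_T/2}F_\ell(T,\ell^{-n-1/2}X).
\end{gather*}
Here, with some $\xi_i\in\{0,\pm1\}$,
\[C_i(X)=Y^{e_{i-1}/2}X^{(e_{i-1}-e_i)/2}\times\begin{cases}(1-\xi_iX)^{-1}&\text{if $i$ is odd,}\\(1-\xi_iY^{-1}X)(1-X^2)^{-1}&\text{if $i$ is even.}\end{cases}\]
Let $Q_i(Z)$ be the polynomial $X^{e_i/2}\calf_i(X)$, where $X=Z$ for odd $i$ and $X=YZ$ for even $i$. The recursion becomes
\[Q_i(Z)=\frac{Q_{i-1}(Z)}{1-\xi_iZ}\pm\frac{Z^{e_i}Q_{i-1}(Z^{-1})}{1-\xi_iZ^{-1}}\]
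if $i$ is odd, and
\[Q_i(Z)=\frac{(1-\xi_iZ)Q_{i-1}(\ell Z)\pm\ell^{e_i/2}Z^{e_i-e_{i-1}+1}(\ell Z-\xi_i)Q_{i-1}(Z)}{1-\ell Z^2}\]
if $i$ is even. The denominators are units in $\ZZ((Z))$, so $Q_i\in\ZZ[Z]$ by induction. The symmetry of $\calf_{2n}$ gives $\ell^{\frke_T/2}F_\ell(T,\ell^{-n-1}Z)=Z^{\frke_T}Q_{2n}(Z^{-1})$.
\end{proof}

For a quadratic space $V$ of even dimension over $\QQ_\ell$ or $\RR$, let $\omega_V$ be the Weil representation of $G_{2n}$ on $\cals(V^{2n})$. Let $R(V)$ be the space of the functions $g\mapsto\omega_V(g)\phi(0)$. We recall a result of Kudla and Rallis \cite{KR2}.

\begin{proposition}\label{prop.2.2}
Let $V^\pm$ be the two spaces of dimension $2n+2$ over $\QQ_\ell$ with discriminant character $\chi_\ell$. Then $I(\chi_\ell,1)=R(V^+)+R(V^-)$, and
\[A(\chi_\ell)=R(V^+)\cap R(V^-)\]
is its unique irreducible submodule. If $\chi_\ell\ne1$, then $I(\chi_\ell,1)/A(\chi_\ell)\simeq R(V_0^+)\oplus R(V_0^-)$, where $V_0^\pm$ are the two spaces of dimension $2n$ with character $\chi_\ell$. If $n=1$ and $\chi_\ell=1$, then $A(\chi_\ell)=R(V)$ with $V$ the quaternion division algebra.
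\end{proposition}

If $\chi\chi_T(\ell)=1$, then one of $V^\pm$ does not represent $T$. Hence
\begin{equation}\label{eq.vanish}
W_T(h)=0\qquad\text{if }h\in A(\chi_\ell)\text{ and }\chi\chi_T(\ell)=1.
\end{equation}

Now let $q$ be an odd prime with $\chi(q)=-1$, and put $K=G_n(\ZZ_q)$, with volume one. Let $t$ be the element of the spherical Hecke algebra of $G_n(\QQ_q)$ whose Satake transform is $\mathcal P^n$, where
\[\mathcal P=\prod_{i=1}^n(1+x_i)(1+x_i^{-1}).\]
The half sum of the positive roots is integral, so $t$ takes values in $\ZZ[1/q]$. Let $h_q\in I(\chi_q,1)$ be the function supported on the open orbit such that
\[h_q(\delta\iota(g,1))=t(g).\]

\begin{proposition}\label{prop.2.3}
The function $h_q$ is integral, is invariant under $\iota(K\times K)$, and belongs to $A(\chi_q)$.
\end{proposition}
\begin{proof}
The first two assertions follow from the definition. Let $h'$ be defined in the same way from the characteristic function of $K$. Since $t(g^{-1})=t(g)$, we obtain $h_q$ by letting $t$ act on $h'$ through the first factor $G_n$. Let $V_0$ be one of $V_0^\pm$. Then $R(V_0)$ is a quotient of $\cals(V_0^n)\otimes\cals(V_0^n)$. By Proposition \ref{prop.2.2}, it suffices to show that $t$ annihilates $\cals(V_0^n)^K$.

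This space injects into the Jacquet module along $P_n$, and $t$ acts there by $\mathcal P^n$, regarded as a Hecke operator of $\GL_n$. The Jacquet module is the space of Schwartz functions on the set of maps $x:\QQ_q^n\to V_0$ with totally isotropic image. The Witt index of $V_0$ is $n-1$, so the rank $r$ of $x$ satisfies $0\le r\le n-1$. Thus we have a filtration with $n$ steps. The step of rank $r$ is induced from the stabilizer of $\ker x$ in $\GL_n$. In normalized induction, $\GL(\ker x)=\GL_{n-r}$ acts on the inducing module by $\chi_q(\det)|\det|^c$, where
\[c=n-\frac{n+1}2-\frac r2=\frac{n-r-1}2.\]
One of the Satake parameters of this character is $\chi(q)=-1$. Hence $\mathcal P$ is zero on each step, and $\mathcal P^n$ is zero on the whole module.
\end{proof}

\section{Eisenstein newforms and their lifts}
In this section $f\in S_2(\Gamma_0(q))$ is Eisenstein modulo $\frkp$, with $p\ge5$. For $\ell\ne q$ choose a root $z_\ell$ of $X^2-a_\ell X+\ell$ such that $z_\ell\equiv1\bmod\frkp$. We have $|z_\ell|=\ell^{1/2}$, so $I(\chi_\ell,z_\ell)$ is irreducible (cf. \cite{KR2}). Put $z_q=1$, and put $z(u)=\prod_\ell z_\ell^{\ord_\ell(u)}$ for $u\in\QQ_{>0}$.

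\begin{proposition}\label{prop.3.1}
There is an eigenform $g=\sum c(m)\bfe(mz)$ in the Kohnen plus space $S^+_{3/2}(\Gamma_0(4q))$, corresponding to $f$, such that $c(m)\in\calo_\frkp$ and
\[c(|d|)\equiv(1-\chi_d(q))H(d)\bmod\frkp\]
for every negative fundamental discriminant $d$.
\end{proposition}
\begin{proof}
Consider the functions on the set of ideal classes of a maximal order in the quaternion algebra ramified at $q$ and $\infty$. Let $\phi$ be an eigenfunction corresponding to $f$, with values in $\calo_\frkp$ and non-zero modulo $\frkp$. The free module on this set is locally free of rank one over the Hecke algebra at the Eisenstein maximal ideal (cf. \cite{Ma1} and [\cite{Em}, Theorem 0.5]). Hence $\phi$ is constant modulo $\frkp$, and we may assume $\phi\equiv1$. The ternary theta map of [\cite{Gr}, \S12] is Hecke equivariant and is defined over $\ZZ[1/6]$. Suitably normalized, it sends the constant function $1$ to a form whose $|d|$-th coefficient is $(1-\chi_d(q))H(d)$. We take for $g$ the image of $\phi$.
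\end{proof}

Let $\eta$ be a positive integer, and put $\chi=\chi_{(-1)^{n+1}\eta}$. Let $S'$ be a finite set of primes containing $q$ and the primes at which $\chi$ ramifies. Let $h_\ell\in I(\chi_\ell,1)$ for $\ell\in S'$, and assume that the vector at $q$ lies in $A(\chi_q)$. Put
\[\cala(T;(z_\ell))=\prod_{\ell\in S'}W_T(h_{\ell,z_\ell})\prod_{\ell\notin S'}F_\ell\bigl(T,\chi(\ell)z_\ell\ell^{-n-1}\bigr).\]
The following is the main theorem of Ikeda and Yamana \cite{IY}, applied to $f\otimes\chi_{-1}$ in even degree. The power of $\det T$ in their Fourier expansion has been absorbed in the function $a$.

\begin{theorem}\label{th.3.1}
There is a function $a:\QQ_{>0}\to\CC$, independent of $n$ and $\eta$, with the following property. The representation $A(\chi_q)\otimes\bigotimes'_{\ell\ne q}I(\chi_\ell,z_\ell)$ embeds in the space of Siegel cusp forms of degree $2n$ and weight $n+1$. Up to a non-zero constant independent of the $h_\ell$, the image of $\bigotimes_{\ell\in S'}h_{\ell,z_\ell}\otimes\bigotimes_{\ell\notin S'}h^0_{z_\ell}$ is
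\[\cali(Z)=\sum_{T>0}a(\eta\det T)\,\cala(T;(z_\ell))\,\bfe(\tr(TZ)).\]
\end{theorem}

The cuspidal representation generated by these forms is the lift $\Pi$ of Theorem \ref{th.1.2}.

\begin{proposition}\label{prop.3.2}
After multiplying $a$ by a non-zero constant, we have
\[a(u^2|d|/4)=u\,z(u)^{-1}\frac{c(|d|)}{1-\chi_d(q)}\]
for all $u\in\QQ_{>0}$ and all negative fundamental discriminants $d$ with $\chi_d(q)\ne1$.
\end{proposition}
\begin{proof}
Take $n=\eta=1$ and $S'=\{q\}$. At $q$ take the vector $h\in A(1)$ attached to the maximal order of the quaternion division algebra. It is fixed by the Siegel parahoric subgroup. Let $T$ be half-integral, with upper left entry $1$ and $4\det T=|d|$. Up to a non-zero constant, the integral defining $W_T(h)$ is the local density of $|d|$ for the lattice $\langle-\varepsilon,-q,\varepsilon q\rangle$ of pure quaternions, where $\varepsilon$ is a non-square unit. This density is $2$, $1+q^{-1}$ or $0$ according as $\chi_d(q)$ is $-1$, $0$ or $1$. Hence
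\begin{equation}\label{eq.density}
W_T(h)=C(1-\chi_d(q))
\end{equation}
with $C\ne0$ independent of $d$.

Let $A\in\GL_2(\QQ)$ have determinant $u>0$. By a change of variables,
\[W_T(\mathbf m(A)h_z)=z^{-\ord_\ell(u)}|u|_\ell\,W_{{}^t\!ATA}(h_z)\]
at each prime $\ell$, and the automorphy factor of $\mathbf m(A)$ in weight two is $u^2$. Thus the equivariance of the embedding gives
\begin{equation}\label{eq.scale}
a(u^2|d|/4)=u\,z(u)^{-1}a(|d|/4)\qquad(\chi_d(q)\ne1).
\end{equation}

The first Fourier--Jacobi coefficient of $\cali$ is a Jacobi cusp form of weight two and index one for $\Gamma_0(q)$. It corresponds to a form $g'\in S^+_{3/2}(\Gamma_0(4q))$ (cf. \cite{Kr}). By \eqref{eq.density}, the $|d|$-th coefficient of $g'$ is $C(1-\chi_d(q))a(|d|/4)$. Since the embedding is non-zero, \eqref{eq.vanish} and \eqref{eq.scale} show that $g'\ne0$. Let $\ell\ne q$, and define $s_r$ by $\sum s_rX^r=(1-a_\ell X+\ell X^2)^{-1}$. For a primitive binary $T$ with $\frke_T=2r$, the formula of [\cite{IK}, Section 8, (1.1)] gives
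\[\ell^rz_\ell^{-r}F_\ell(T,z_\ell\ell^{-2})=s_r-\chi_T(\ell)s_{r-1}.\]
Together with \eqref{eq.scale}, this says that $g'|T(\ell^2)=a_\ell g'$ for odd $\ell\ne q$. By Kohnen's multiplicity one theorem \cite{Ko1}, $g'$ is a multiple of $g$.
\end{proof}

\section{A congruence with the Siegel Eisenstein series}
From now on $\chi$ is as in Theorem \ref{th.1.1}, $\eta$ is its conductor, and $\chi(q)=-1$. Let $S$ be a finite set of primes containing the divisors of $2\eta$ and not containing $q$. Put $S'=S\cup\{q\}$. We take integral vectors $h_\ell$ for $\ell\in S$, and the vector $h_q$ of Proposition \ref{prop.2.3}. Let $\cali$ be the form in Theorem \ref{th.3.1}, with $a$ normalized as in Proposition \ref{prop.3.2}.

Let $E(g,s)$ be the Siegel Eisenstein series on $G_{2n}(\AAA)$, induced from $\chi|\cdot|^s$, attached to the flat section whose value at $s=1/2$ is
\[h=h_\infty\otimes\bigotimes_{\ell\in S'}h_\ell\otimes\bigotimes_{\ell\notin S'}h^0.\]
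Here $h_\infty$ is the standard vector of weight $n+1$. Put
\[b^{S'}(s)=L^{S'}(s+n+1/2,\chi)\prod_{j=1}^n\zeta^{S'}(2s+2j-1).\]
For $T>0$ we write $\eta\det T=u^2|d|/4$, with $u>0$ and $d$ a negative fundamental discriminant. Then $\chi\chi_T=\chi_d$.

\begin{proposition}\label{prop.4.1}
The series $E(g,s)$ is holomorphic at $s=1/2$. There is a constant $C_0\ne0$, depending only on $n$ and $\eta$, such that $C_0b^{S'}(1/2)E(g,1/2)$ corresponds to a holomorphic modular form $\cale$ of weight $n+1$ whose $T$-th Fourier coefficient, for $T>0$, is
\[u\,H(d)\,\cala(T;(1)).\]
\end{proposition}
\begin{proof}
By Proposition \ref{prop.2.2}, each $h_\ell$ is a sum of vectors in $R(V^+)$ and $R(V^-)$, while $h_q$ lies in both. We can therefore choose the Hasse invariant at $q$ so that the product formula holds. Since $\chi(-1)=(-1)^{n+1}$, it follows that $h$ is a finite sum of Siegel--Weil sections attached to positive definite spaces of dimension $2n+2$ over $\QQ$, with the Gaussian at infinity. By the Siegel--Weil formula for anisotropic spaces \cite{KR1}, $E(g,s)$ is holomorphic at $s=1/2$, and its value is a linear combination of holomorphic theta series.

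The $T$-th coefficient of $E(g,s)$ is the product of the local integrals. By \eqref{eq.siegel}, the finite places contribute $L(1,\chi_d)\,b^{S'}(1/2)^{-1}\cala(T;(1))$ at $s=1/2$. The real place contributes a non-zero constant times $(\det T)^{1/2}$ (cf. \cite{Sh1}). The class number formula completes the proof.
\end{proof}

The singular coefficients are controlled by the next lemma, whose idea is due to B\"ocherer and Kikuta \cite{BK}.

\begin{lemma}\label{lem.4.1}
Let $\Psi$ be a holomorphic modular form of degree $2n$ and weight $n+1$ for $\Gamma(M)$. Assume that $p\nmid M$ and $p>4n+5$. If its Fourier coefficients $A(T)$ lie in $\frkp$ for all $T>0$, then they lie in $\frkp$ for all $T$.
\end{lemma}
\begin{proof}
The space of such modular forms has a basis whose coefficients lie in a number field and have bounded denominators (cf. \cite{Sh2}). It contains no non-zero singular form, since the weight exceeds $n$ (cf. \cite{Fr}). Hence $\Psi$ is a $\overline\QQ$-linear combination of this basis.

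Suppose that the assertion is false. After scaling, we may assume that $\Psi$ is $\frkp$-integral and non-zero modulo $\frkp$. Let $r<2n$ be the largest rank of a matrix $T$ with $A(T)\notin\frkp$. We replace $\Psi(Z)$ by $\Psi(M\,{}^tUZU)$ for a suitable $U\in\GL_{2n}(\ZZ)$. Then we may assume that $T=T_0\bot O$ with $T_0>0$ half-integral of degree $r$. Put
\[\phi_0(\tau)=\sum_{m\ge0}A(T_0\bot m\bot O)\,\bfe(m\tau).\]
By the choice of $r$, it is congruent to a non-zero constant.

Apply the Siegel operator down to degree $r+1$, and let $\phi(\tau,z)$ be the $T_0$-th Fourier--Jacobi coefficient. Then $\phi(\tau,Mz)$ is a Jacobi form of index $M^2T_0$ for $\Gamma_1(M^2)\ltimes\ZZ^{2r}$, and $\phi_0$ is the component at $0$ in its theta decomposition. By the transformation law of theta series, $\phi_0^4$ is a modular form of weight $4n+4-2r$ for $\Gamma_0(p^a)\cap\Gamma_1(M')$, for some $a\ge0$ and some $M'$ prime to $p$. Through the canonical subgroup, it defines a modular form modulo $p$ of this weight on the ordinary locus. Its $q$-expansion is a non-zero constant, so $p-1$ divides $4n+4-2r$ (cf. [\cite{Ka}, \S4.4]). This contradicts $p>4n+5$.
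\end{proof}

\begin{theorem}\label{th.4.1}
Assume that $p\notin S$ and $p>4n+5$. Then all Fourier coefficients of $\cali$ and $\cale$ lie in $\calo_\frkp$, and $\cali\equiv\cale\bmod\frkp$.
\end{theorem}
\begin{proof}
Both forms have level prime to $p$. By Lemma \ref{lem.4.1}, applied to $\cale-\cali$, it suffices to compare the coefficients with $T>0$. Both are zero if $T$ is not half-integral at $p$. By \eqref{eq.vanish}, both are zero also if $\chi_d(q)=1$. In the remaining case they are
\[z(u)^{-1}\frac{c(|d|)}{1-\chi_d(q)}\cdot u\,\cala(T;(z_\ell))\qquad\text{and}\qquad H(d)\cdot u\,\cala(T;(1)).\]
As $p\nmid2\eta$, we have $\ord_p(u)=\frke_T/2$, where $\frke_T$ is computed at $p$. Apply Proposition \ref{prop.2.1} at $p$ and Lemma \ref{lem.2.1} at the primes of $S'$. We see that $u\,\cala(T;(z_\ell))$ is a Laurent polynomial in finitely many $z_\ell$ with coefficients in $\calo_\frkp$. The assertion now follows from $z_\ell\equiv1$ and Proposition \ref{prop.3.1}.
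\end{proof}

\section{The pullback formula}
Let $\sigma$ satisfy (A). We now take for $S$ the set of primes which divide $2\eta$ or at which $\sigma$ ramifies. By \cite{Ar}, $\sigma$ transfers to an isobaric sum of unitary cuspidal representations of general linear groups. If $\chi$ is one of them, then $\Delta_q(-1)=0$ whenever $\chi(q)=-1$, and there is nothing to prove. We exclude this case. Then $L^S(s,\sigma\otimes\chi)$ is holomorphic at $s=1$, and by \cite{JS} we have
\begin{equation}\label{eq.edge}
L^S(1,\sigma\otimes\chi)\ne0.
\end{equation}

Fix a factorizable vector $\varphi\in\sigma$ of norm one, which is unramified outside $S$ and of lowest weight at infinity. Let $D$ be an element of the complexified enveloping algebra of $G_{2n}(\RR)$. We regard a holomorphic modular form $\Psi$ as a function on $G_{2n}(\AAA)$, and put
\[\Lambda(\Psi)=\int_{[G_n]}\int_{[G_n]}(D\Psi)(\iota(g_1,g_2))\,\overline{\varphi(g_1)}\,\varphi(g_2^\natural)\,dg_1\,dg_2.\]

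\begin{proposition}\label{prop.5.1}
There are $D$, integral vectors $h_\ell$ $(\ell\in S)$, and $C_1\in\CC^\times$ such that, for every $q\notin S$ with $\chi(q)=-1$,
\[\Lambda(\cale)=C_1\,\Delta_q(-1)^n\,\Delta_q(-q^{-1}).\]
\end{proposition}
\begin{proof}
For a local section $h$ put
\[Z_v(h)=\int_{G_n(\QQ_v)}h(\delta\iota(g,1))\,\langle\varphi_v,\sigma_v(g)\varphi_v\rangle\,dg.\]
Since $\sigma_v$ is tempered, this converges absolutely near $s=1/2$ (cf. \cite{Ya}). We apply the basic identity and the unramified computation of \cite{PSR} to $DE(g,s)$, and put $s=1/2$. Up to a constant depending only on the measures, we obtain
\[\Lambda(\cale)=C_0\,L^{S'}(1,\sigma\otimes\chi)\,Z_\infty(Dh_\infty)\,Z_q(h_q)\prod_{\ell\in S}Z_\ell(h_\ell).\]
By the definition of $h_q$, we have $Z_q(h_q)=(\Delta_q(-1)/2)^n$. We also have
\[L^{S'}(1,\sigma\otimes\chi)=L^S(1,\sigma\otimes\chi)\,\Delta_q(-q^{-1}).\]
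In view of \eqref{eq.edge}, it remains to make the other local integrals non-zero.

Let $\ell\in S$. The linear form $Z_\ell$ on $I(\chi_\ell,1)$ is non-zero, as one sees from a section supported in a small neighbourhood of $P_{2n}\delta$. The integral vectors span $I(\chi_\ell,1)$, so $Z_\ell(h_\ell)\ne0$ for one of them.

At the real place, let $V$ be positive definite of dimension $2n+2$. The Harish-Chandra module of $R(V)$ is generated by $h_\infty$. By \cite{KV}, $\sigma_\infty$ occurs in the Weil representation on $\cals(V^n)$; it corresponds to the highest weight $(k_1-n-1,\ldots,k_n-n-1,0)$ of $O(V)$. The matrix coefficients of Fock vectors in $\cals(V^n)$ are of the form $g\mapsto h(\delta\iota(g,1))$ with $h$ in the above module. Hence there is $D$ such that
\[(Dh_\infty)(\delta\iota(g,1))=\langle\sigma_\infty(g)\varphi_\infty,\varphi_\infty\rangle.\]
For this $D$ we have $Z_\infty(Dh_\infty)>0$.
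\end{proof}

We fix these $D$ and $h_\ell$. Let $M\ge3$ be an integer, with prime factors in $S$, such that the $h_\ell$ $(\ell\in S)$ have level $M$. Let $\calv$ be the space of holomorphic modular forms of degree $2n$ and weight $n+1$, {\it of arbitrary level}, which are invariant under $\iota(\Gamma(M)\times\Gamma(M))$. By Proposition \ref{prop.2.3}, $\cali$ and $\cale$ belong to $\calv$ for all $q$ and $f$. For $\Psi\in\calv$ with Fourier coefficients $A(T)$, put
\[m_{\alpha,T_1,T_2}(\Psi)=\sum_{R\in M_n(\QQ)}R^\alpha A\begin{pmatrix}T_1&R\\{}^t\!R&T_2\end{pmatrix},\]
where $T_1,T_2\in\Sym_n(\QQ)$ and $R^\alpha$ is a monomial in the entries of $R$. This is a finite sum.

\begin{lemma}\label{lem.5.1}
The restriction of $\Lambda$ to $\calv$ is a finite $\CC$-linear combination of the linear forms $m_{\alpha,T_1,T_2}$.
\end{lemma}
\begin{proof}
Write $Z=\left(\begin{smallmatrix}Z_1&U\\{}^tU&Z_2\end{smallmatrix}\right)$, and let $\calv_j\subset\calv$ consist of the forms which vanish to order at least $j$ along $U=0$. For $\Psi\in\calv_j$, the term of degree $j$ in its Taylor expansion in $U$ is a vector-valued modular form for $\Gamma(M)\times\Gamma(M)$, of a weight depending only on $n$ and $j$. Hence $\calv_j/\calv_{j+1}$ is finite-dimensional. If $r$ is the order of $D$, then $\Lambda$ vanishes on $\calv_{r+1}$. On the other hand, $\calv_{r+1}$ is the common kernel of the $m_{\alpha,T_1,T_2}$ with $|\alpha|\le r$. These forms therefore span the dual of the finite-dimensional space $\calv/\calv_{r+1}$.
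\end{proof}

\section{Proof of Theorem \ref{th.1.2}}
By Lemma \ref{lem.5.1} we can write $\Lambda=\sum_j\lambda_jm_j$ on $\calv$, with $\lambda_j\in\CC$ and each $m_j$ of the form $m_{\alpha,T_1,T_2}$. Choose a $\overline\QQ$-linear map $\theta:\CC\to\overline\QQ$ with $\theta(C_1)=1$. Let $\Sigma$ consist of the primes in $S$, the primes $p\le4n+5$, and the primes dividing a common denominator of the algebraic numbers $\theta(\lambda_j)$. None of these choices involves $\frkp$, $q$ or $f$.

Let $\frkp$, $q$ and $f$ be as in Theorem \ref{th.1.1}. Then $q\equiv1\bmod p$, so $q$ is odd and $q\notin S$. The levels of $\cali$ and $\cale$ are prime to $p$. Hence the matrices $R$ which contribute to $m_j$ are $p$-integral. By Theorem \ref{th.4.1}, $m_j(\cali)$ and $m_j(\cale)$ are congruent elements of $\calo_\frkp$. By Proposition \ref{prop.5.1}, we have
\begin{align*}
\theta(\Lambda(\cali))=\sum_j\theta(\lambda_j)m_j(\cali)&\equiv\sum_j\theta(\lambda_j)m_j(\cale)\\
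&=\Delta_q(-1)^n\Delta_q(-q^{-1})\equiv\Delta_q(-1)^{n+1}\not\equiv0\bmod\frkp.
\end{align*}
Thus $\Lambda(\cali)\ne0$, which is \eqref{eq.period} for $\Psi=D\cali$. \hfill$\Box$

\section{Proof of Theorem \ref{th.1.1}}
Let $\tau$ be the cuspidal representation of $\mathrm{PGL}_2(\AAA)$ generated by $f\otimes\chi$. It is tempered everywhere. For almost all $v$, $\tau_v$ is the principal series attached to a unitary character $\mu_v$ and its inverse, and $\Pi_v=I_{2n}(\mu_v)$. In this section $S$ denotes a sufficiently large finite set of places. Theorem \ref{th.1.1} follows from Theorem \ref{th.1.2} and the next result, whose proof does not use the Eisenstein congruence.

\begin{theorem}\label{th.7.1}
If \eqref{eq.period} holds for some $\Psi\in\Pi$ and $\varphi\in\sigma$, then $L(1/2,\sigma\times\tau)\ne0$.
\end{theorem}

Write the symplectic space of $G_{2n+2}$ as $W_1\bot W_2$, according to $\iota:G_{n+2}\times G_n\to G_{2n+2}$. Let $X\subset W_1$ be the standard isotropic subspace of dimension $j$, where $1\le j\le n+2$. Let $Q_j\subset G_{n+2}$ and $Q_j'\subset G_{2n+2}$ be its stabilizers, with unipotent radicals $N_j$ and $N_j'$. Then $N_j$ is normal in $N_j'$, and $N_j'/N_j\simeq X\otimes W_2$. A linear map $y:X\to W_2$ defines a character $\psi_y$ of $N_j'$ by
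\[x\otimes x'\mapsto\psi(\langle y(x),x'\rangle).\]
If $Y=y(X)$ is isotropic, let $U_Y$ be the unipotent radical of its stabilizer in $G_n$. This group fixes $Y$ pointwise, so it preserves $\psi_y$.

\begin{lemma}\label{lem.7.1}
Let $v$ be a finite place, and let $J$ be the space of $(N_j',\psi_y)$-coinvariants of $I_{2n+2}(\mu_v)$. If $Y$ is not isotropic, then $J=0$. If $Y$ is isotropic, then $U_Y(\QQ_v)$ acts trivially on $J$.
\end{lemma}
\begin{proof}
We regard $I_{2n+2}(\mu_v)$ as the space of sections of a line bundle on the variety of Lagrangian subspaces. The $N_j'$-orbit of a Lagrangian $L$ is determined by $L\cap X$ and by the image $L_0$ of $L\cap X^\perp$ in $X^\perp/X$. Split the space as $X\oplus W_0\oplus X^*$ with $W_2\subset W_0$. Then each orbit contains a subspace
\[L=(L\cap X)\oplus L_0\oplus(L\cap X^*)\]
with $L_0$ Lagrangian in $W_0$. The subgroup $X\otimes L_0$ of $N_j'$ fixes $L$, and acts trivially on the fibre at $L$. Hence the coinvariants of this orbit are zero unless $Y\perp L_0$, that is, unless $Y\subset L_0$. In the latter case $Y$ is isotropic and $U_Y$ fixes $L$. The coinvariants are then at most one-dimensional, and $U_Y$ acts on them as on the fibre at $L$, which is trivially.

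Filter by $\dim(L\cap X)$. Each graded piece of $J$ is the space of compactly supported sections of a sheaf on the set of pairs $(L\cap X,L_0)$, and its stalks have just been described. This proves the first assertion, and shows that $U_Y(\QQ_v)$ acts trivially on the graded pieces. Since this group is a union of compact subgroups, it acts trivially on $J$.
\end{proof}

\begin{lemma}\label{lem.7.2}
There is a non-zero representation $\calr$ of $G_{2n+2}(\AAA)$ on square-integrable automorphic forms with the following properties.
\begin{itemize}
\item[(1)] The constant terms of $\calr$ along $Q_j'$ vanish for $j\ne2$.
\item[(2)] The constant terms along $Q_2'$, restricted to $\GL_2(\AAA)\times G_{2n}(\AAA)$, form the space $\tau|\det|^{n+1}\otimes\Pi$.
\item[(3)] For $v\notin S$, the component at $v$ of every irreducible summand of $\calr$ is a subquotient of $I_{2n+2}(\mu_v)$.
\end{itemize}
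\end{lemma}
\begin{proof}
Consider the Eisenstein series induced from $\tau|\det|^s\otimes\Pi$ on $Q_2'$, with sections unramified outside $S$. By the Gindikin--Karpelevich formula, its intertwining operator is the product of the local operators in $S$ and of
\[\frac{L^S(s,\tau)}{L^S(s+1,\tau)}\cdot\frac{L^S(s-n+1/2,\tau\times\tau)}{L^S(s+n+1/2,\tau\times\tau)}\cdot\frac{\zeta^S(2s)}{\zeta^S(2s+1)}.\]
This has a pole at $s=n+1/2$, and a standard local intertwining operator does not vanish at any $s$. Let $\calr$ be generated by the residues there. It is non-zero and square-integrable, and satisfies (1) (cf. \cite{MW}). The square root of the modulus character of $Q_2'$ is $|\det|^{2n+3/2}$. Hence the restricted constant terms form a non-zero submodule of the irreducible module $\tau|\det|^{n+1}\otimes\Pi$. This gives (2). Finally, the Satake parameters of $\calr$ outside $S$ are those of $I_{2n+2}(\mu_v)$, which gives (3).
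\end{proof}

{\bf Proof of Theorem \ref{th.7.1}.} For $\rho\in\calr$ and $g\in G_{n+2}(\AAA)$ put
\[\Phi(g)=\int_{[G_n]}\rho(\iota(g,x))\,\varphi(x^\natural)\,dx.\]
This is a $K$-finite function of uniform moderate growth on $[G_{n+2}]$. We first show that its constant terms are
\begin{equation}\label{eq.tower}
\Phi_{Q_j}(g)=\int_{[G_n]}\rho_{Q_j'}(\iota(g,x))\,\varphi(x^\natural)\,dx.
\end{equation}
The average of $\rho$ over $[N_j]$ has the Fourier expansion $\sum_y\rho_y$, where $y$ runs over the rational maps $X\to W_2$ and $\rho_y$ is the $(N_j',\psi_y)$-coefficient. The sum of the absolute values has moderate growth, and $\rho_0=\rho_{Q_j'}$. Let $y\ne0$, and take $v\notin S$. By Lemmas \ref{lem.7.1} and \ref{lem.7.2}, either $\rho_y=0$, or $Y$ is isotropic and $\rho_y$ is left invariant under $U_Y(\QQ_v)$. In the latter case $\rho_y$ is left invariant under $U_Y(\AAA)$, since $U_Y(\QQ)U_Y(\QQ_v)$ is dense in this group. The $G_n(\QQ)$-orbit of $y$ contributes
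\[\int_{G_y(\QQ)\backslash G_n(\AAA)}\rho_y(\iota(g,x))\,\varphi(x^\natural)\,dx,\]
where $G_y$ is the stabilizer of $y$. As $U_Y$ is normal in $G_y$ and $\varphi$ is cuspidal, this integral vanishes. This proves \eqref{eq.tower}.

It follows that the constant terms of $\Phi$ vanish along all proper standard parabolic subgroups except $Q_2$. The square root of the modulus character of $Q_2$ is $|\det|^{n+3/2}$. By Lemma \ref{lem.7.2}(2), $\Phi_{Q_2}$ therefore lies in the normalized induced representation of
\[\tau|\det|^{-1/2}\otimes\mathcal M,\]
where $\mathcal M$ consists of the functions $g_1\mapsto\int_{[G_n]}\Psi'(\iota(g_1,x))\varphi(x^\natural)\,dx$ with $\Psi'\in\Pi$. These functions are nearly holomorphic, and their Fourier coefficients are supported on positive definite matrices. Hence they are cusp forms. By \eqref{eq.period} and Lemma \ref{lem.7.2}(2), we can choose $\rho$ so that the $\sigma$-isotypic component of $\Phi_{Q_2}$ is non-zero.

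By [\cite{MW}, I.2.12], $\Phi-\Phi_{Q_2}$ is rapidly decreasing on a Siegel set. Since the exponent $-1/2$ is negative, $\Phi$ and all its derivatives are square-integrable. Let $\Phi^0$ be the projection of $\Phi$ to the orthogonal complement of the cuspidal spectrum. It has the same constant terms as $\Phi$. An ideal of finite codimension in the centre of the enveloping algebra annihilates $\Phi_{Q_2}$. Its elements send $\Phi^0$ to functions which are both cuspidal and orthogonal to all cusp forms, so they annihilate $\Phi^0$. Thus $\Phi^0$ is a square-integrable automorphic form with cuspidal support on the maximal parabolic subgroup $Q_2$.

By Langlands' description of the residual spectrum (cf. [\cite{MW}, V.3.13]), $\Phi^0$ is a sum of residues at $s=1/2$ of Eisenstein series attached to $\tau|\det|^s\otimes\sigma'$, with $\sigma'$ cuspidal. By the choice of $\rho$, the representation $\sigma$ occurs among the $\sigma'$. Hence the intertwining operator for $\tau|\det|^s\otimes\sigma$ has a pole at $s=1/2$. For $S$ large, this operator is
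\[\frac{L^S(s,\sigma\times\tau)\,\zeta^S(2s)}{L^S(s+1,\sigma\times\tau)\,\zeta^S(2s+1)}\bigotimes_{v\in S}M_v(s).\]
Since $\sigma$ and $\tau$ are tempered, the local operators $M_v(s)$ are holomorphic at $s=1/2$, and the denominator is an absolutely convergent Euler product there. The pole of $\zeta^S(2s)$ is simple, so $L^S(s,\sigma\times\tau)$ does not vanish at $s=1/2$. The omitted local factors are finite and non-zero at this point, and the proof is complete. \hfill$\Box$

\medskip
{\bf Proof of Corollary \ref{cor.1.1}.} Let $\pi_i$ have degree $2n_i+1$ and central character $\omega_i$. Then $\omega_i^2=1$ and $\omega_{i,\infty}(-1)=(-1)^{n_i+\epsilon}$. The representation $\pi_i'=\pi_i\otimes\omega_i$ has trivial central character, and is tempered everywhere (cf. \cite{Ca}). It is a simple generic parameter for $G_{n_i}$, so every member of its packet is cuspidal automorphic by \cite{Ar}. Hence $\pi_i'$ is the transfer of a representation $\sigma_i$ which satisfies (A).

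Choose an odd prime $\ell_0$ at which all the $\pi_i$ are unramified. Choose a quadratic character $\xi$, ramified at $\ell_0$, with $\xi(-1)=(-1)^{\epsilon+1}$. Theorem \ref{th.1.1} applies to each pair $(\sigma_i,\omega_i\xi)$. Take $p\ne\ell_0$ outside the resulting finite sets, and a prime $\frkp$ above $p$. By \cite{CH}, there are $\frkp$-adic Galois representations whose reciprocal characteristic polynomials of Frobenius are the polynomials $\Delta_q$ of the $\sigma_i$. Let $E$ be the number field cut out by their reductions, by the $\omega_i$, and by the $p$-th roots of unity. It is unramified at $\ell_0$. By Chebotarev's theorem, the primes $q$ which split completely in $E$ and satisfy $\xi(q)=-1$ have positive density. For almost all of them and for every $i$, we have
\[q\equiv1\bmod p,\qquad\omega_i\xi(q)=-1,\qquad\Delta_q(-1)\equiv2^{2n_i+1}\bmod\frkp.\]
Any newform of level $q$ which is Eisenstein modulo $\frkp$ now has the required property. \hfill$\Box$

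\section{Examples}
(1) Let $F$ be a cuspidal Hecke eigenform of level one, degree $n$ and weight $k\ge n+1$, which satisfies the Ramanujan conjecture. Let $\lambda_F(q)$ be its eigenvalue for $T(q)$. In terms of the classical Satake parameters, we have $\lambda_F(q)=\beta_0\prod_i(1+\beta_i)$ and $\beta_0^2\beta_1\cdots\beta_n=q^{nk-n(n+1)/2}$. Hence
\[\Delta_q(-1)=2\,q^{n(n+1)/2-nk}\lambda_F(q)^2.\]
Thus, for $p\notin\Sigma$, the standard $L$-function of $F$ twisted by $f\otimes\chi$ has non-zero central value whenever $f$ is Eisenstein modulo $\frkp$, $\chi(q)=-1$ and $\lambda_F(q)\notin\frkp$.

\medskip
(2) Let $C$ be an elliptic curve over $\QQ$ without complex multiplication. By \cite{NT}, $\Sym^{2n}C$ is cuspidal automorphic for every $n$, and it is the transfer of a representation satisfying (A). Let $\alpha$ and $\alpha'$ be the Frobenius eigenvalues of $C$ at a good prime $q$. Then
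\[\Delta_q(-1)=\prod_{j=-n}^n\bigl(1+(\alpha/\alpha')^j\bigr).\]
If $p$ divides both $q-1$ and $\#C(\mathbb F_q)$, then $\alpha\equiv\alpha'\equiv1$, and $\Delta_q(-1)\equiv2^{2n+1}$. If moreover $p\notin\Sigma$ and $\chi(q)=-1$, we obtain
\[L(1/2,\Sym^{2n}C\times(f\otimes\chi))\ne0\]
for every $f$ of level $q$ which is Eisenstein modulo a prime above $p$.

\medskip
(3) We compute the root number of $\sigma\times(f\otimes\chi)$, where $\sigma$ and $\chi$ are unramified at $q$ and $f$ has $a_q=1$. The real place contributes $(-1)^{n+1}$. At a prime $\ell\ne q$, $\tau_\ell$ is a principal series, and the contribution is $\chi_\ell(-1)$. The product over these primes is $\chi(-1)=(-1)^{n+1}$. At $q$ the contribution is $(-\chi(q))^{2n+1}$. Hence the root number is $-\chi(q)$, and the central value vanishes when $\chi(q)=1$.

\end{document}
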